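\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\oo}{\mathfrak o}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Homology for Smale spaces via smooth models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37D20, 55N35; Secondary 37B30, 46L80.}
\keywords{Smale spaces, solenoids, homology, Conley index, basic sets.}

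\begin{abstract}
Amini, Putnam and Saeidi Gholikandi computed Putnam's homology for one-dimensional solenoids. We extend their formulas to all non-wandering Smale spaces. For a locally maximal hyperbolic set, the stable and unstable homology are the cohomological and homological Conley indices, twisted by the orientation of the unstable bundle. We also prove that every Smale space is conjugate to such a set, and that every irreducible one is conjugate to a basic set of a structurally stable diffeomorphism of a sphere. We deduce formulas for solenoids of every dimension, an integral duality, and a spectral sequence from the stable homology of any non-wandering Smale space to the $K$-theory of its unstable algebra.
\end{abstract}

\maketitle

\section*{Introduction}

Ruelle \cite{Ru} introduced Smale spaces in order to study the basic sets of Axiom A diffeomorphisms without reference to an ambient manifold. To a non-wandering Smale space $(X,\varphi)$, Putnam \cite{Pu} associated groups $H^s_k(X,\varphi)$ and $H^u_k(X,\varphi)$, $k\in\Z$, which extend Krieger's dimension groups. They are defined through symbolic covers and are hard to compute directly. Amini, Putnam and Saeidi Gholikandi \cite{APS} found them for the one-dimensional solenoids of Williams. Their answer depends on orientability, and in the non-orientable case it contains a copy of $\Z_2$ in both $H^s_0$ and $H^u_1$.

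Since then, Proietti and Yamashita have identified Putnam's homology with groupoid homology \cite{PY3}. When the unstable sets are Euclidean spaces, they have identified $H^s_*$ with the cohomology of $X$, twisted by an orientation sheaf \cite{PY4}. Both theories are also known for expanding maps of flat manifolds \cite{Ch}. For zero-dimensional basic sets, Bowen and Franks \cite{BF} had related a signed transition matrix to the homology of a filtration. Deeley \cite{De} compared the eigenvalues on a signed version of Putnam's homology with those on the homology of a filtration, and raised the possibility of a closer relation.

Our aim is to compute both theories in terms of ordinary homology, with no hypothesis on the stable or unstable sets. There are two steps. The first is to show that, for a locally maximal hyperbolic set, Putnam's groups are Conley indices with twisted coefficients (Theorem \ref{main1}). This combines the results of Proietti and Yamashita with the description of the index by Robbin and Salamon \cite{RS}. The second is to show that every Smale space is conjugate to such a set (Theorems \ref{model} and \ref{sphere}). Williams \cite{W1,W2} proved this for solenoids; to our knowledge the general case is new. It follows that the homology of any non-wandering Smale space comes from one self-map of one finite complex (Theorem \ref{main2}).

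The same complex computes the $K$-theory of the unstable $C^*$-algebra. This gives the spectral sequence asked for in \cite[Question 8.4.1]{Pu}. Such a sequence was known when the stable sets \cite{PY2} or the unstable sets \cite{PY3} are totally disconnected. In general the $K$-groups were known to have finite rank \cite{PY3}, and a rational comparison with homology is available for torsion-free ample groupoids \cite{PY5}.

Section 1 collects background on Smale spaces and hyperbolic sets. In Section 2 we construct the smooth models. Section 3 opens with the statements of the homology theorems and their consequences, and closes with their proofs.

\section{Smale spaces}

\begin{definition}
A homeomorphism $\varphi$ of a compact metric space $(X,\rho)$ is a \emph{Smale space} if there are $\varepsilon_X>0$, $0<\lambda<1$ and a continuous map $[\,\cdot,\cdot\,]$ into $X$, defined on pairs at distance at most $\varepsilon_X$, with the following properties. Whenever the terms are defined,
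\[
[x,x]=x,\qquad [x,[y,z]]=[x,z]=[[x,y],z],\qquad [\varphi x,\varphi y]=\varphi[x,y].
\]
Moreover, $\rho(\varphi x,\varphi y)\le\lambda\rho(x,y)$ if $[x,y]=y$, and $\rho(\varphi^{-1}x,\varphi^{-1}y)\le\lambda\rho(x,y)$ if $[x,y]=x$.
\end{definition}

A Smale space is expansive and has the shadowing property \cite[Chapter 7]{Ru}. If it is non-wandering, its periodic points are dense. In that case, choose a finite invariant set $P$ meeting each irreducible component. Let $T$ be the union of the stable classes of the points of $P$, with the locally compact topology generated by local stable sets. Unstable equivalence, restricted to $T$, is an amenable \'etale groupoid $G^u$ \cite{PS}. We number the unstable theory as in \cite{APS}, so that
\begin{equation}\label{flip}
H^u_k(X,\varphi)=H^s_{-k}(X,\varphi^{-1}).
\end{equation}

We need two results on the groupoid homology of Crainic and Moerdijk \cite{CM}.

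\begin{theorem}[{\cite[Theorem A]{PY3}}]\label{PYA}
If $(X,\varphi)$ is a non-wandering Smale space, then $H^s_k(X,\varphi)\cong H_k(G^u,\Z)$ for all $k$.
\end{theorem}

Through this isomorphism we regard $H^s_k(X,\varphi)$ as a module over $R=\Z[t,t^{-1}]$, with $t$ induced by the action of $\varphi^{-1}$ on $G^u$.

\begin{theorem}[{\cite[Theorem B]{PY4}}]\label{PYB}
Let $W$ be a locally compact, second countable, finite-dimensional lamination whose leaf relation, with the holonomy topology, is a fibre bundle over $W$ with fibre $\R^d$. Let $G$ be the restriction of this relation to a complete transversal, and let $\oo_W$ be the rank one local system of orientations of the leaves. Then
\[
H_k(G,\Z)\cong H_c^{d-k}(W;\oo_W).
\]
\end{theorem}

The isomorphism is composed of canonical maps, so it respects automorphisms of the lamination which preserve the transversal. The theorem applies with $W=X$ when the unstable sets of $X$ are homeomorphic to $\R^d$ \cite[Section 3]{PY4}.

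\subsection{Hyperbolic sets}

Let $f$ be a $C^1$ diffeomorphism of an $m$-manifold $M$, and let $\Lambda$ be a compact hyperbolic set with splitting $E^s\oplus E^u$. We always assume that $E^u$ has constant rank $d$. A compact neighbourhood of $\Lambda$ is \emph{isolating} if $\Lambda$ is its largest invariant subset, and $\Lambda$ is \emph{locally maximal} if it has an isolating neighbourhood. In that case $(\Lambda,f)$ is a Smale space for a suitable metric, and the following standard facts hold \cite{HPPS,Rob}.

\begin{itemize}
\item[(U1)] The local unstable manifolds $W^u_\varepsilon(x)$, $x\in\Lambda$, are parametrized by a continuous family of $C^1$ embeddings $e_x$ of discs in $E^u_x$, with $e_x(0)=x$ and $De_x(0)$ the inclusion. If $f$ is $C^\infty$, the family is continuous in the $C^\infty$ topology.
\item[(U2)] For every $\varepsilon>0$, a point whose backward orbit stays sufficiently close to $\Lambda$ lies in $W^u_\varepsilon(x)$ for some $x\in\Lambda$.
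\end{itemize}

Let $\oo^u$ be the rank one local system of orientations of $E^u$. The derivative of $f$ gives an isomorphism $f^*\oo^u\cong\oo^u$. Both the system and the isomorphism extend to a neighbourhood of $\Lambda$.

\begin{definition}[\cite{FR}]\label{pair}
A \emph{filtration pair} for $\Lambda$ consists of compact sets $L\subset N$, each the closure of its interior, such that
\begin{enumerate}
\item $\overline{N\setminus L}$ is an isolating neighbourhood of $\Lambda$,
\item $L$ is a neighbourhood in $N$ of $\{x\in N: f(x)\notin\Int N\}$,
\item $f(L)\cap\overline{N\setminus L}=\emptyset$.
\end{enumerate}
\end{definition}

We call the pair \emph{admissible} if it is homeomorphic to a finite simplicial pair, $\oo^u$ has been extended to $N\cup f(N)$, and the isomorphism $f^*\oo^u\cong\oo^u$ has been extended to $N$. By \cite[Theorem 3.7]{FR}, every neighbourhood of $\Lambda$ contains an admissible pair.

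The map $f$ sends $(N,L)$ into $(N\cup f(L),L\cup f(L))$. By (3), the inclusion of the first pair in the second is an excision. Hence $f$ induces endomorphisms $f_*$ of $H_*(N,L;\oo^u)$ and $f^*$ of $H^*(N,L;\oo^u)$. It also induces a continuous pointed self-map of $N/L$ \cite[Theorem 3.8]{FR}.

For an endomorphism $\alpha$ of an abelian group $A$, we write $\varinjlim(A,\alpha)$ for the limit of $A\xrightarrow{\alpha}A\xrightarrow{\alpha}\cdots$. This is an $R$-module, with $t$ acting by $\alpha$. The torsion subgroup of $A$ is denoted $\Tor A$.

\section{Smooth models}

The purpose of this section is to place an arbitrary Smale space inside a manifold. Most of the argument uses only expansiveness.

\begin{theorem}\label{model}
Let $\varphi$ be an expansive homeomorphism of a compact metrizable space $X$. For some $n$, there is a polynomial automorphism $F$ of $\R^{4n}$, with Jacobian $1$, having a hyperbolic set $\Lambda$ such that:
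\begin{enumerate}
\item $(\Lambda,F)$ is topologically conjugate to $(X,\varphi)$;
\item if $(X,\varphi)$ is a Smale space, then $\Lambda$ is locally maximal;
\item $E^u$ has rank $2n$ and has a trivialization in which $DF|E^u\colon\Lambda\to GL_{2n}(\R)$ is homotopic to the constant map with value the identity.
\end{enumerate}
\end{theorem}

The idea is that, in a suitable metric, the present is locally a contracting function of the past and the future. We transfer this relation to Euclidean space, using Kuratowski's embedding and a local form of McShane's extension formula, and then solve it by the contraction principle. Finding orbits in this way is familiar from the anti-integrable limit \cite{AA}. For expanding maps, contracting polyhedral models were constructed by Nekrashevych \cite{Ne}.

By Fathi's theorem \cite[Theorem 5.1]{Fa}, there are a compatible metric $\rho$ and constants $\mu>1$ and $\varepsilon_0>0$ such that
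\begin{equation}\label{fathi}
\max\{\rho(\varphi x,\varphi y),\rho(\varphi^{-1}x,\varphi^{-1}y)\}\ge\min\{\mu\rho(x,y),\varepsilon_0\}
\end{equation}
for all $x,y\in X$. We rescale so that $X$ has diameter at most $1$. Fix $\mu^{-1}<c<\theta<1$, and then $r>0$ with
\begin{equation}\label{r}
\frac{3r}{c-\mu^{-1}}+2r\le\frac{\varepsilon_0}{2}.
\end{equation}
In particular, $r<\varepsilon_0/10$. Throughout this section, Euclidean spaces carry the maximum norm and linear maps the associated operator norm.

\begin{lemma}\label{poly}
Let $0<\delta\le r$. There are an even integer $n$, a continuous map $\kappa\colon X\to[0,1]^n$ and a polynomial map $Q\colon\R^{2n}\to\R^n$ such that, with $p(x)=(\kappa(\varphi^{-1}x),\kappa(\varphi x))$, the following hold for all $x,y\in X$:
\begin{enumerate}
\item $\rho(x,y)-\delta\le|\kappa(x)-\kappa(y)|\le\rho(x,y)$,
\item $|Q(p(x))-\kappa(x)|\le3\delta$,
\item $\|DQ(q)\|\le c+\delta$ whenever $|q-p(x)|\le r/2$.
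\end{enumerate}
\end{lemma}

\begin{proof}
Take a $\delta/2$-dense list $y_1,\dots,y_n$ of even length, and put $\kappa_i(x)=\rho(x,y_i)$. The triangle inequality gives (1). From (1) and \eqref{fathi},
\begin{equation}\label{loclip}
|\kappa(x)-\kappa(y)|\le\mu^{-1}\bigl(|p(x)-p(y)|+\delta\bigr)\quad\text{if }|p(x)-p(y)|<\varepsilon_0-\delta.
\end{equation}
For $q$ within distance $r$ of $p(X)$, define
\[
u_i(q)=\min\{\kappa_i(y)+c\,|q-p(y)| : y\in X,\ |q-p(y)|\le\varepsilon_0/2\}.
\]
Suppose that $|q-p(x)|\le r$, that $y$ attains the minimum, and that $\ell=|q-p(y)|$. Since $|p(x)-p(y)|\le\ell+r<\varepsilon_0-\delta$, we may apply \eqref{loclip}. Comparing $y$ with the competitor $x$ gives
\[
\kappa_i(x)-\mu^{-1}(\ell+r+\delta)+c\ell\le u_i(q)\le\kappa_i(x)+cr,
\]
so $(c-\mu^{-1})\ell\le3r$. By \eqref{r}, the point $y$ is then a competitor for every $q'$ with $|q'-p(x)|\le r$. Hence $u_i(q')\le u_i(q)+c|q-q'|$. This shows that $u=(u_1,\dots,u_n)$ is $c$-Lipschitz on the ball of radius $r$ about each $p(x)$. When $q=p(x)$, the displayed comparison holds with $0$ in place of $r$, and it gives $|u(p(x))-\kappa(x)|\le\delta$.

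Convolve $u$ with a smooth probability density supported in the ball of radius $\min\{\delta,r/4\}$. The result is smooth on the open $3r/4$-neighbourhood of $p(X)$. There its derivative has norm at most $c$, and it differs from $u$ by at most $\delta$. Let $Q$ be a polynomial map approximating this function and its derivative within $\delta$ on the closed $r/2$-neighbourhood of $p(X)$.
\end{proof}

Note that $r$ does not depend on $\delta$. Choose $0<\tau\le r/4$; if $(X,\varphi)$ is a Smale space, take it so small that every $3\tau$-pseudo-orbit is $r/4$-shadowed by an orbit. Then choose $\delta>0$ with
\[
c+3\delta\le\theta,\qquad \delta':=\frac{5\delta}{1-\theta}<\tau,
\]
and apply Lemma \ref{poly}. We consider the recurrence
\begin{equation}\label{rec}
z_j=Q(z_{j-1},z_{j+1})+\delta(z_{j-2}+z_{j+2}),\qquad z_j\in\R^n,\ j\in\Z.
\end{equation}
The last term is there so that \eqref{rec} can be solved in both directions. Its solutions correspond to the orbits of the polynomial automorphism
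\[
F(z_{-2},z_{-1},z_0,z_1)=\bigl(z_{-1},\,z_0,\,z_1,\,\delta^{-1}(z_0-Q(z_{-1},z_1))-z_{-2}\bigr),
\]
whose Jacobian is $1$.

\begin{lemma}\label{conj}
For each $x\in X$, the set
\[
\mathcal B_x=\{(z_j)_{j\in\Z} : |z_j-\kappa(\varphi^jx)|\le r/2\text{ for all }j\}
\]
contains exactly one solution $z(x)$ of \eqref{rec}. The map $\iota(x)=(z_j(x))_{-2\le j\le1}$ is a conjugacy from $(X,\varphi)$ onto a compact invariant set $\Lambda$ of $F$. If $(X,\varphi)$ is a Smale space, then $\Lambda$ has an isolating neighbourhood.
\end{lemma}

\begin{proof}
Regard the right-hand side of \eqref{rec} as an operator on $\mathcal B_x$, with the supremum norm. By Lemma \ref{poly}, it is $\theta$-Lipschitz and moves the centre by at most $5\delta$. Since $\delta'<r/2$, it maps $\mathcal B_x$ into itself. So it has a unique fixed point $z(x)$, and
\begin{equation}\label{close}
|z_j(x)-\kappa(\varphi^jx)|\le\delta'\quad\text{for all }j.
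\end{equation}
Uniqueness gives $z_j(\varphi x)=z_{j+1}(x)$, that is, $\iota\varphi=F\iota$. If $x_i\to x$, then every coordinatewise limit point of $z(x_i)$ is a solution lying in $\mathcal B_x$. Thus $\iota$ is continuous.

If $\iota(x)=\iota(y)$, then $z(x)=z(y)$. By \eqref{close}, the number $S=\sup_j\rho(\varphi^jx,\varphi^jy)$ is at most $2\delta'+\delta<\varepsilon_0$. Now \eqref{fathi} gives $\mu S\le S$, so $x=y$.

Finally, let $(X,\varphi)$ be a Smale space. The open set
\[
O=\bigcup_{x\in X}\{(z_{-2},\dots,z_1): |z_i-\kappa(\varphi^ix)|<\tau\text{ for }-2\le i\le1\}
\]
contains $\Lambda$, by \eqref{close}. Let $z$ be a solution whose $F$-orbit stays in $O$. There are $x_j\in X$ with $|z_j-\kappa(x_j)|<\tau$ and $|z_{j+1}-\kappa(\varphi x_j)|<\tau$. Hence $\rho(\varphi x_j,x_{j+1})<2\tau+\delta<3\tau$. If the orbit of $x$ shadows this pseudo-orbit within $r/4$, then $|z_j-\kappa(\varphi^jx)|\le\tau+r/4\le r/2$ for all $j$. Therefore $z=z(x)$, and any compact neighbourhood of $\Lambda$ in $O$ is isolating.
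\end{proof}

\begin{lemma}\label{hyp}
The set $\Lambda$ is hyperbolic, and part \textup{(3)} of Theorem \ref{model} holds.
\end{lemma}

\begin{proof}
The $DF$-orbits of tangent vectors $(v_{-2},v_{-1},v_0,v_1)$ at $\iota(x)$ correspond to the solutions of
\begin{equation}\label{lin}
v_j=Q_j(v_{j-1},v_{j+1})+\delta(v_{j-2}+v_{j+2}),
\end{equation}
where $Q_j=DQ(z_{j-1}(x),z_{j+1}(x))$. Here $\|Q_j\|+2\delta\le\theta$.

Given $v_{-2}$ and $v_{-1}$, the contraction principle gives a unique bounded sequence $(v_j)_{j\ge0}$ satisfying \eqref{lin} for $j\ge0$. Put $m_j=\sup_{i\ge j}|v_i|$. Then $m_j\le\theta m_{j-2}$ for $j\ge0$, and in particular $m_{-2}=\max\{|v_{-2}|,|v_{-1}|\}$. So the vectors with bounded forward orbit form an invariant subspace $E^s$. It is the graph of a linear map $(v_{-2},v_{-1})\mapsto(v_0,v_1)$ of norm at most $\theta$, and $\|DF^j|E^s\|\le\theta^{\lfloor j/2\rfloor}$ for $j\ge0$.

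Reversing time, the vectors with bounded backward orbit form an invariant subspace $E^u$. It is the graph of a linear map $(v_0,v_1)\mapsto(v_{-2},v_{-1})$ of norm at most $\theta$, and it satisfies the same estimate for $DF^{-j}$. Since $\theta<1$, the two graphs are complementary. They depend continuously on $x$, by the limit argument of Lemma \ref{conj}. Hence $\Lambda$ is hyperbolic, and $(v_0,v_1)$ trivializes $E^u$.

Now replace $Q_j$ in \eqref{lin} by $\sigma Q_j$, for $0\le\sigma\le1$. Each of these equations defines an invertible linear cocycle over $\Lambda$, to which the same argument applies. The unstable bundles depend continuously on $(x,\sigma)$ and are all trivialized by $(v_0,v_1)$. We obtain a homotopy of maps $\Lambda\to GL_{2n}(\R)$. At $\sigma=0$ it is the constant map $(v_0,v_1)\mapsto(v_1,\nu v_0)$, where $\nu>1$ and $\nu+\nu^{-1}=\delta^{-1}$. As $n$ is even, this matrix has positive determinant, and so it can be joined to the identity.
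\end{proof}

Lemmas \ref{conj} and \ref{hyp} prove Theorem \ref{model}. The map $F$ may have other, non-hyperbolic, recurrence. This does not affect our computations, but it can be removed by adding one dimension.

\begin{theorem}\label{sphere}
Let $(X,\varphi)$ be a non-wandering Smale space. There is a $C^\infty$ diffeomorphism of a sphere, satisfying Axiom A and strong transversality, whose non-wandering set consists of a sink, a source and two disjoint copies of $(X,\varphi)$. In particular, every irreducible Smale space is conjugate to a basic set of a structurally stable diffeomorphism of a sphere.
\end{theorem}

\begin{proof}
Take $F$ and $\Lambda$ from Theorem \ref{model}, put $m=4n$, and let $C$ be an isolating neighbourhood. Since $F$ preserves orientation, it is isotopic to the identity of $\R^m$. Isotopy extension gives a smooth family $F_\sigma$, $0\le\sigma\le1$, of diffeomorphisms of $S^m=\R^m\cup\{\infty\}$, with $F_0$ the identity and $F_1=F$ on $C$. Let $I=[-\frac12,\frac12]$, and choose smooth maps as follows:
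\begin{itemize}
\item $\beta\colon S^m\to[0,1]$ is $0$ near $\Lambda$ and $1$ outside $C$;
\item $\chi\colon\R\to[0,1]$ has compact support and is $1$ on $[-1,1]$;
\item $a\colon\R\to\R$ has positive derivative, $a(s)=s+2$ for large $|s|$, $a(s)>s$ outside $I$, $a(s)<s$ in the interior of $I$, and $a'(\pm\frac12)\ne1$.
\end{itemize}
Define a map of $S^m\times\R$ by
\[
h(x,s)=(F_{\chi(s')}(x),s'),\qquad s'=(1-\beta(x))a(s)+\beta(x)(s+2).
\]
It is the composite of the diffeomorphisms $(x,s)\mapsto(x,s')$ and $(x,s)\mapsto(F_{\chi(s)}(x),s)$. For large $|s|$ it is $(x,s)\mapsto(x,s+2)$. In the coordinate $e^{-s}x\in\R^{m+1}$, with $S^m$ the unit sphere, this is multiplication by $e^{-2}$. So $h$ extends to a diffeomorphism of $S^{m+1}$ with a hyperbolic sink at $s=+\infty$ and a hyperbolic source at $s=-\infty$.

If $|s_0|>\frac12$, then $h$ maps the closed ball $\{s\ge s_0\}$ into its interior. It follows that a point with $s>\frac12$ tends to the sink, that a point with $s<-\frac12$ tends backwards to the source, and that neither is chain recurrent. Suppose instead that a full orbit $(x_j,s_j)$ stays in $S^m\times I$. Then $\beta(x_j)<1$, so $x_j\in C$ and $x_{j+1}=F(x_j)$ for all $j$. Thus the orbit lies in $\Lambda\times I$. Near this set, $h$ is the product $F\times a$.

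The restriction of $h$ to its chain recurrent set is again chain recurrent \cite{Rob}, and the only chain recurrent points of $a|I$ are $\pm\frac12$. So the chain recurrent set of $h$ is contained in the union of the sink, the source and $\Lambda\times\{\pm\frac12\}$. This union is hyperbolic and has dense periodic points. It is therefore the non-wandering set, and Axiom A holds.

Transversality is automatic at a point in the basin of the sink or of the source. Any other point has the form $(x,s)\in\Lambda\times I$. Its stable and unstable tangent spaces contain $E^s_x$ and $E^u_x$, respectively. The $s$-direction lies in the first if $s<\frac12$, and in the second if $s>-\frac12$. This proves strong transversality, and structural stability follows from Robbin's theorem \cite{Ro}.
\end{proof}

\section{Homology}

\subsection{Statement of the results}

The first theorem concerns any given smooth model.

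\begin{theorem}\label{main1}
Let $\Lambda$ be a locally maximal hyperbolic set of a $C^1$ diffeomorphism $f$, with $f|\Lambda$ non-wandering and $E^u$ of rank $d$. For every admissible filtration pair $(N,L)$ and every $k\in\Z$,
\begin{align*}
H^s_k(\Lambda,f)&\cong\varinjlim\bigl(H^{d-k}(N,L;\oo^u),f^*\bigr),\\
H^u_k(\Lambda,f)&\cong\varinjlim\bigl(H_{d-k}(N,L;\oo^u),f_*\bigr).
\end{align*}
The first isomorphism is $R$-linear.
\end{theorem}

In particular, once shifted by $d$, these twisted Conley indices depend only on the conjugacy class of $f|\Lambda$. The second theorem assumes no smooth structure.

\begin{theorem}\label{main2}
Let $(X,\varphi)$ be a non-wandering Smale space. There are a finite pointed CW complex $Y$, a pointed map $g\colon Y\to Y$ and an even integer $d$ such that, for all $k\in\Z$,
\begin{align*}
H^s_k(X,\varphi)&\cong\varinjlim\bigl(\widetilde H^{d-k}(Y;\Z),g^*\bigr),\\
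H^u_k(X,\varphi)&\cong\varinjlim\bigl(\widetilde H_{d-k}(Y;\Z),g_*\bigr),\\
K_k(C^*(G^u))&\cong\varinjlim\bigl(\widetilde K^{k}(Y),g^*\bigr).
\end{align*}
The first isomorphism is $R$-linear. One may take $Y=N/L$, with the induced map, for any sufficiently small admissible filtration pair of the model in Theorem \ref{model}.
\end{theorem}

All proofs are given in the next subsection. The first consequence shows that the matching torsion in \cite[Corollary 3.3]{APS} is a general phenomenon.

\begin{corollary}\label{dual}
Let $(X,\varphi)$ be a non-wandering Smale space, with homology groups $H^s_k$ and $H^u_k$. Their torsion subgroups are finite, and as abelian groups
\[
H^u_k\cong\Ext^1_R\bigl(H^s_k/\Tor H^s_k,\,R\bigr)\oplus\Tor H^s_{k-1}.
\]
The first summand is torsion free. In particular, $\Tor H^u_k\cong\Tor H^s_{k-1}$.
\end{corollary}

\begin{corollary}\label{Kth}
For every non-wandering Smale space there is a convergent spectral sequence
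\[
E^2_{p,q}=H^s_p(X,\varphi)\otimes K_q(\mathbb C)\ \Longrightarrow\ K_{p+q}(C^*(G^u)).
\]
The groups $K_i(C^*(G^u))$ have finite torsion subgroups, and
\[
K_i(C^*(G^u))\otimes\Q\cong\bigoplus_{j\in\Z}H^s_{i+2j}(X,\varphi)\otimes\Q.
\]
\end{corollary}

The last isomorphism can fail over $\Z$; see \cite{Ch}. For a solenoid, the complex may be taken to be the one which defines it.

\begin{theorem}\label{sol}
Let $g$ be a self-map of a finite complex $B$. Suppose that the shift on $X=\varprojlim(B,g)$ is a non-wandering Smale space $(X,\varphi)$ whose unstable sets are homeomorphic to $\R^d$. Let $\oo$ be a rank one local system on $B$, with an isomorphism $g^*\oo\cong\oo$, which induces the orientation system of the unstable sets together with the action of $\varphi$ on it. Then
\[
H^s_k(X,\varphi)\cong\varinjlim\bigl(H^{d-k}(B;\oo),g^*\bigr),\qquad
H^u_k(X,\varphi)\cong\varinjlim\bigl(H_{d-k}(B;\oo),g_*\bigr).
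\]
\end{theorem}

The first of these formulas is a direct consequence of \cite{PY3,PY4}; it is the second that uses our results. The theorem covers Williams solenoids of every dimension \cite{W2}, where $B$ is a branched manifold and $\oo$ is the orientation system of its tangent bundle.

\begin{example}
Let $d=1$. As in \cite[Section 2]{APS}, pass to a power and suppose that $B$ is a wedge of circles with edge set $\mathcal E$. We may also suppose that $g$ flattens a neighbourhood of the vertex onto an arc and preserves the germs of the two halves of this arc. Define $w\in\Z^{\mathcal E}$ to be $1$ on an edge if both its ends go to the first half, $-1$ if both go to the second, and $0$ otherwise. The solenoid is orientable exactly when $w=0$ \cite[Lemma 2.9]{APS}. Up to sign, the cellular cochain and chain complexes with coefficients in $\oo$ are
\[
\Z\xrightarrow{\ 2w\ }\Z^{\mathcal E}\qquad\text{and}\qquad\Z^{\mathcal E}\xrightarrow{\ 2w^*\ }\Z,
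\]
where $w^*$ is the transpose of $w$. The map $g$ acts trivially on $\Z$. On $\Z^{\mathcal E}$ the twist cancels the signs of the edge substitution, so the two limits are the dimension groups $D^s$ and $D^u$ of its unsigned matrix. Theorem \ref{sol} gives
\[
(H^s_0,H^s_1,H^u_0,H^u_1)\cong
\begin{cases}
(D^s,\ \Z,\ D^u,\ \Z)&\text{if }w=0,\\
(D^s/\langle2w\rangle,\ 0,\ \ker(w^*\colon D^u\to\Z),\ \Z_2)&\text{if }w\ne0,
\end{cases}
\]
and all other groups vanish. These are Theorems 3.1 and 3.2 of \cite{APS}.
\end{example}

\begin{example}
Let $\Lambda$ be a basic set of an Axiom A diffeomorphism without cycles, isolated between the terms $M_{i-1}\subset M_i$ of a filtration by submanifolds with boundary. If $E^u$ has an invariant orientation, then $(M_i,M_{i-1})$ is admissible with constant coefficients, and
\[
H^u_k(\Lambda,f)\cong\varinjlim\bigl(H_{d-k}(M_i,M_{i-1};\Z),f_*\bigr),
\]
whatever the dimension of $\Lambda$. The twist cannot be dropped in general. For Smale's horseshoe the untwisted limit is zero, whereas $H^u_0\cong\Z[1/2]$.
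\end{example}

\subsection{Proofs}

Let $\Lambda$ be as in Theorem \ref{main1}. Its unstable sets need not be manifolds, so Theorem \ref{PYB} does not apply to $\Lambda$ itself. We apply it instead to the union of the unstable manifolds, with the intrinsic topology of \cite{RS}.

Let $V\supset\Lambda$ be open, with $\overline V$ isolating. Give
\[
W_V=\{x: f^{-j}(x)\in V\text{ for all }j\ge0\}
\]
the topology induced from $M$. The compact sets $\bigcap_{i\ge j}f^{i}(f^{-2j}\overline V)=\bigcap_{i\ge-j}f^i(\overline V)$ decrease to $\Lambda$. So backward orbits which stay in $\overline V$ approach $\Lambda$ uniformly, and on such orbits membership of $W_V$ is a finite number of open conditions. Hence $W_V$ is locally compact and is open in $f(W_V)$. We give
\[
W=\bigcup_{j\ge0}f^j(W_V)
\]
the inductive limit topology, which for the same reason does not depend on $V$. The space $W$ is locally compact, Hausdorff, second countable and finite-dimensional, and $f$ acts on it as a homeomorphism. By (U2), it is the union of the unstable manifolds $W^u(x)$, $x\in\Lambda$.

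\begin{lemma}\label{lam}
The unstable manifolds form a lamination of $W$. The space $T$ is a complete transversal, on which the leaf relation is $G^u$. With the holonomy topology,
\[
\widetilde W=\{(x,y): x\in T,\ y\in W^u(x)\}
\]
is a fibre bundle over $T$ with fibre $\R^d$. Consequently there is an $R$-linear isomorphism
\[
H^s_k(\Lambda,f)\cong H_c^{d-k}(W;\oo_W),
\]
where $t$ acts on the right by $f^*$.
\end{lemma}

\begin{proof}
Fix $x\in\Lambda$ and trivialize $E^u$ near $x$. Consider $(y,v)\mapsto e_y(v)$, for $y$ in a small closed local stable set of $x$ in $\Lambda$ and $v$ in a small closed disc. This is a continuous map into $W_V$. It is injective, since a local stable set meets a local unstable manifold at most once, and so it is an embedding. By (U2), a point of $W$ close to $x$ lies on a very small local unstable manifold of some $z\in\Lambda$ close to $x$. It then lies on the local unstable manifold of $y=[x,z]$. Thus the image is a neighbourhood of $x$ in $W$, and after shrinking we obtain a flow box. Such boxes and their images under powers of $f$ cover $W$. They are compatible because their plaques are local unstable manifolds.

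Every unstable class of $\Lambda$ meets $T$, so $T$ is a complete transversal. If $x,x'\in T$ lie in one leaf, then $f^{-j}x$ and $f^{-j}x'$ lie in one plaque for large $j$. The holonomy between them is therefore $y\mapsto f^j[f^{-j}x',f^{-j}y]$. The graphs of these maps form the usual base for the topology of $G^u$.

Choose an adapted Riemannian metric. Near $0\in E^u_x$, the map $e_{fx}^{-1}fe_x$ is $C^1$-close to the linear expansion $Df|E^u_x$, uniformly in $x$. Interpolating between them with a bump function gives a continuous family of diffeomorphisms $E^u_x\to E^u_{fx}$. These agree with $e_{fx}^{-1}fe_x$ on a ball of fixed radius, and their inverses are uniform contractions. For $v\in E^u_x$, let $v_j\in E^u_{f^{-j}x}$ be its $j$th preimage under this family. For large $j$, the point
\[
\Phi_x(v)=f^j\bigl(e_{f^{-j}x}(v_j)\bigr)
\]
is defined and independent of $j$. Each $\Phi_x$ is a bijection from $E^u_x$ onto $W^u(x)$. For bounded $v$ a single $j$ suffices, and then $\Phi$ is a flow box chart up to a fibrewise change of coordinates. So $\Phi$ identifies the vector bundle $E^u|T$ with $\widetilde W$.

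Locally, the leaf relation of $W$ is a pull-back of $\widetilde W\to T$. It is therefore a fibre bundle with fibre $\R^d$, and Theorems \ref{PYA} and \ref{PYB} give the last statement.
\end{proof}

Now fix an admissible pair $(N,L)$, and put
\[
U=N\setminus L,\qquad V=(\Int N)\setminus L.
\]
By Definition \ref{pair}, we have $\Lambda\subset V$ and $f(U)\subset\Int N$. So $W_V$ is also the set of points whose backward orbit stays in $U$.

On $W_V$ there are two equivariant local systems, $\oo^u$ and $\oo_W$, which agree on $\Lambda$. This identification extends equivariantly to a neighbourhood of $\Lambda$ in $W_V$. That neighbourhood contains $f^{-j}(W_V)$ for large $j$, so by applying $f^j$ we may identify the two systems on all of $W_V$.

The next lemma is a form of the theorem of Robbin and Salamon \cite{RS} on the unstable set, allowing local coefficients.

\begin{lemma}\label{coh}
There are isomorphisms
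\[
H_c^*(W;\oo_W)\cong\varinjlim\bigl(H^*(N,L;\oo^u),f^*\bigr),\qquad
K^*(W)\cong\varinjlim\bigl(\widetilde K^*(N/L),f^*\bigr),
\]
which commute with $f^*$. Here $K^*$ denotes $K$-theory with compact supports.
\end{lemma}

\begin{proof}
Write $\cH$ for either compactly supported theory. On the right we then have $\varinjlim(\cH(U),f^*)$. Put
\[
U_j=\bigcap_{i=0}^jf^i(U),\qquad D_j=f^{-j}(U_j).
\]
Since $f(L)$ misses $U$, induction shows that $U_j$ is closed in $U$. Since $f(U)\subset N$, the set $D_j$ is open in $U$. The map $(f^*)^j$ restricts a class to $U_j$, pulls it back to $D_j$, and extends it by zero to $U$. Also $\bigcap_jU_j=W_V$, so $\cH(W_V)=\varinjlim_j\cH(U_j)$ by continuity.

Let $\gamma$ be the endomorphism of $\cH(W_V)$ which pulls back to $f^{-1}(W_V)$ and extends by zero. Since $D_j\cap W_V=f^{-j}(W_V)$, the restriction map $\cH(U)\to\cH(W_V)$ intertwines $f^*$ and $\gamma$. A class in its kernel vanishes on some $U_j$, and so it is killed by $(f^*)^j$. On the other hand, any $\xi\in\cH(W_V)$ extends to some $U_j$. Pulling this extension back to $D_j$ and extending by zero gives a class on $U$ which restricts to $\gamma^j\xi$. Therefore
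\[
\varinjlim(\cH(U),f^*)\cong\varinjlim(\cH(W_V),\gamma)\cong\varinjlim_j\cH(f^jW_V)=\cH(W).\qedhere
\]
\end{proof}

Let $W'$ be the lamination obtained from $f^{-1}$ in place of $f$. Its leaves are the stable manifolds, of dimension $m-d$. The following is a version of time duality for the Conley index; compare \cite{Sz}.

\begin{lemma}\label{hom}
For every $i$, we have $\varinjlim\bigl(H_i(N,L;\oo^u),f_*\bigr)\cong H_c^{m-i}(W';\oo_{W'})$.
\end{lemma}

\begin{proof}
Homology is taken with coefficients in $\oo^u$. Let $Z$ be the compact set of points whose forward orbit stays in $\overline U$. By Definition \ref{pair}, $Z\subset U$ and $f(Z)\subset V$. Let $A_j$ be the union of $L$ with the set of $x\in N$ for which one of $x,f(x),\dots,f^j(x)$ lies outside $\overline U$. Then $A_0=L$, the sets $A_j$ with $j\ge1$ are open in $N$ and increase to $N\setminus Z$, and $f(A_{j+1})\subset A_j\cup f(L)$.

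For any $L\subset A\subset N$, the inclusion of $(A,L)$ in $(A\cup f(L),L\cup f(L))$ is an excision. So $f_*$ acts on the exact sequence of the triple $(N,N\setminus Z,L)$. In $H_*(N\setminus Z,L)$, it carries the image of $H_*(A_{j+1},L)$ into the image of $H_*(A_j,L)$. Every class comes from some $A_j$, and so is killed by a power of $f_*$. Hence
\[
\varinjlim(H_i(N,L),f_*)\cong\varinjlim(H_i(N,N\setminus Z),f_*).
\]
By excision, $f_*$ can be computed on the neighbourhood $U\cap f^{-1}(U)$ of $Z$ in $N$, which $f$ maps into $V$. Thus $f_*$ factors through $H_i(V,V\setminus Z)$, and the limit equals $\varinjlim(H_i(V,V\setminus Z),f_*)$.

The set $Z\cap V$ is closed in the manifold $V$. It consists of the points whose forward orbit stays in $V$, so it is the set $W'_V$ used to define $W'$. Let $\oo_M$ be the orientation system of $M$. Alexander--Poincar\'e duality \cite[Chapter V]{Br} gives
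\[
H_i(V,V\setminus Z;\oo^u)\cong H_c^{m-i}(W'_V;\oo^u\otimes\oo_M).
\]
On $\Lambda$, the system $\oo^u\otimes\oo_M$ is the orientation system of $E^s$. As before, it is therefore equivariantly isomorphic to $\oo_{W'}$ on $W'_V$. Duality is natural for open embeddings, so $f_*$ corresponds to extension by zero along the open embedding $f\colon W'_V\to W'_V$. The limit is the compactly supported cohomology of $\bigcup_jf^{-j}(W'_V)=W'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The first formula follows from Lemmas \ref{lam} and \ref{coh}. For the second, \eqref{flip} and Lemma \ref{lam}, applied to $f^{-1}$, give
\[
H^u_k(\Lambda,f)\cong H_c^{m-d+k}(W';\oo_{W'}).
\]
Now use Lemma \ref{hom} with $i=d-k$.
\end{proof}

For $K$-theory we use two published results about a second countable, locally compact, Hausdorff groupoid $G$ with Haar system. First, suppose that a universal proper $G$-space is a bundle of smooth manifolds over the unit space, with a fibrewise smooth action and vertical tangent bundle $\mathcal V$. Then $K^{\mathrm{top}}_*(G)\cong K_*(C_0(\mathcal V)\rtimes G)$, by Emerson and Meyer \cite[Sections 1, 6 and 7]{EM}. Second, if $G$ is amenable, then $K^{\mathrm{top}}_*(G)\cong K_*(C^*(G))$, by Tu \cite{Tu}.

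\begin{lemma}\label{BC}
For the model $(\Lambda,F)$ of a non-wandering Smale space given by Theorem \ref{model}, we have $K_*(C^*(G^u))\cong K^*(W)$.
\end{lemma}

\begin{proof}
The groupoid $G^u$ acts on $\widetilde W$ by changing the first coordinate. The action is free and proper, with quotient $W$. By (U1), the space $\widetilde W$ is a bundle of smooth manifolds over $T$, and the action is the identity on each leaf.

Let $Z$ be any proper $G^u$-space. Since $G^u$ is principal and \'etale, $Z\to Z/G^u$ is a local homeomorphism. By Lemma \ref{lam}, the map $(Z\times_T\widetilde W)/G^u\to Z/G^u$ is then a locally trivial bundle with fibre $\R^{2n}$. Its sections are the equivariant maps $Z\to\widetilde W$, so such maps exist and are unique up to homotopy. Thus $\widetilde W$ is universal. The two results just quoted, with Morita invariance, give
\[
K_*(C^*(G^u))\cong K^*(TW),
\]
where $TW$ is the tangent bundle along the leaves of $W$.

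The trivialization of $E^u=TW|\Lambda$ in Theorem \ref{model}(3) extends to a neighbourhood of $\Lambda$ in $W$. So does the homotopy from the matrix of $DF$ to the identity, because $GL_{2n}(\R)$ is an absolute neighbourhood retract. Choose $V$ so small that both are defined on $W_V$, and use $DF^j$ to transport the trivialization to $F^j(W_V)$. On $F^j(W_V)$, the $j$th and $(j+1)$st trivializations are homotopic. Their Bott isomorphisms
\[
K^*(TW|F^jW_V)\cong K^*(F^jW_V)
\]
are therefore compatible with the open inclusions. There is no shift of degree, as the rank is even. In the limit, $K^*(TW)\cong K^*(W)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Take the model of Theorem \ref{model} and put $d=2n$. By part (3) of that theorem, $E^u$ has an invariant orientation. So on a small admissible pair, $\oo^u$ is constant with trivial action. The homology formulas are those of Theorem \ref{main1}. The $K$-theory formula follows from Lemmas \ref{BC} and \ref{coh}.
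\end{proof}

The remaining statements need one algebraic fact.

\begin{lemma}\label{alg}
Let $C$ be a bounded chain complex of finitely generated free abelian groups, with a chain map $\alpha\colon C\to C$. Put $J^i=\varinjlim(H^i(C),\alpha^*)$. Then $\Tor J^i$ is finite, and
\[
\varinjlim(H_i(C),\alpha_*)\cong\Ext^1_R(J^i/\Tor J^i,R)\oplus\Tor J^{i+1}
\]
as abelian groups, the first summand being torsion free.
\end{lemma}

\begin{proof}
The group $\Tor J^i$ is the limit of the finite groups $\Tor H^i(C)$. It is thus isomorphic to the eventual image of $\alpha^*$ on $\Tor H^i(C)$. Let $A$ be the matrix of $\alpha^*$ on $H^i(C)/\Tor H^i(C)\cong\Z^b$. There is a free resolution
\[
0\to R^b\xrightarrow{\ t-A\ }R^b\to J^i/\Tor J^i\to0.
\]
So the $\Ext$ group in the statement is the cokernel of $t-A^{\mathsf T}$. This is the torsion-free group $\varinjlim(\Z^b,A^{\mathsf T})$. Now take the limit of the natural exact sequence
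\[
0\to\Hom(\Tor H^{i+1}(C),\Q/\Z)\to H_i(C)\to\Hom(H^i(C),\Z)\to0.
\]
The right-hand term gives the group just described. The left-hand term gives the dual of the finite group $\Tor J^{i+1}$, which is isomorphic to $\Tor J^{i+1}$. The limit sequence splits, since a finite torsion subgroup of an abelian group is a direct summand.
\end{proof}

Corollary \ref{dual} is Lemma \ref{alg}, with $i=d-k$, applied to the reduced cellular complex of $Y$ in Theorem \ref{main2}.

For Corollary \ref{Kth}, take the Atiyah--Hirzebruch spectral sequence of $Y$. It is natural under $g$ from the second page on, and its filtration is finite. Direct limits are exact, so its limit under $g^*$ is a convergent spectral sequence. Replacing the cohomological degree $i$ by $p=d-i$ gives the stated form, because $d$ is even. The torsion of the $K$-groups is finite by the first two sentences of the proof of Lemma \ref{alg}. The rational isomorphism is the limit of the Chern character of $Y$.

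Finally, consider Theorem \ref{sol}. Theorems \ref{PYA} and \ref{PYB}, with $W=X$, and the continuity of \v Cech cohomology give the first formula as an isomorphism of $R$-modules. Apply Lemma \ref{alg} to the cellular complex of $B$ with coefficients in the self-dual system $\oo$. It identifies $\varinjlim(H_{d-k}(B;\oo),g_*)$ with $\Ext^1_R(H^s_k/\Tor H^s_k,R)\oplus\Tor H^s_{k-1}$. By Corollary \ref{dual}, this group is $H^u_k(X,\varphi)$.

\begin{thebibliography}{99}

\bibitem{APS} M. Amini, I. F. Putnam and S. Saeidi Gholikandi, \emph{Homology for one-dimensional solenoids}, arXiv:1307.0977.

\bibitem{AA} S. Aubry and G. Abramovici, \emph{Chaotic trajectories in the standard map. The concept of anti-integrability}, Phys. D \textbf{43} (1990), 199--219.

\bibitem{BF} R. Bowen and J. Franks, \emph{Homology for zero-dimensional nonwandering sets}, Ann. of Math. \textbf{106} (1977), 73--92.

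\bibitem{Br} G. E. Bredon, \emph{Sheaf Theory}, 2nd ed., Springer, 1997.

\bibitem{Ch} R. Chaiser, M. Coates-Welsh, R. J. Deeley, A. Farhner, J. Giornozi, R. Huq, L. Lorenzo, J. Oyola-Cortes, M. Reardon and A. M. Stocker, \emph{Invariants for the Smale space associated to an expanding endomorphism of a flat manifold}, arXiv:2208.02231.

\bibitem{CM} M. Crainic and I. Moerdijk, \emph{A homology theory for \'etale groupoids}, J. Reine Angew. Math. \textbf{521} (2000), 25--46.

\bibitem{De} R. J. Deeley, \emph{A signed version of Putnam's homology theory: Lefschetz and zeta functions}, arXiv:1612.02066.

\bibitem{EM} H. Emerson and R. Meyer, \emph{Dualities in equivariant Kasparov theory}, New York J. Math. \textbf{16} (2010), 245--313.

\bibitem{Fa} A. Fathi, \emph{Expansiveness, hyperbolicity and Hausdorff dimension}, Comm. Math. Phys. \textbf{126} (1989), 249--262.

\bibitem{FR} J. Franks and D. Richeson, \emph{Shift equivalence and the Conley index}, Trans. Amer. Math. Soc. \textbf{352} (2000), 3305--3322.

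\bibitem{HPPS} M. Hirsch, J. Palis, C. Pugh and M. Shub, \emph{Neighborhoods of hyperbolic sets}, Invent. Math. \textbf{9} (1970), 121--134.

\bibitem{Ne} V. Nekrashevych, \emph{Combinatorial models of expanding dynamical systems}, Ergodic Theory Dynam. Systems \textbf{34} (2014), 938--985.

\bibitem{PY2} V. Proietti and M. Yamashita, \emph{Homology and $K$-theory of dynamical systems II. Smale spaces with totally disconnected transversal}, J. Noncommut. Geom. \textbf{17} (2023); arXiv:2104.10938.

\bibitem{PY3} V. Proietti and M. Yamashita, \emph{Homology and $K$-theory of dynamical systems III. Beyond stably disconnected Smale spaces}, Trans. Amer. Math. Soc. \textbf{378} (2025); arXiv:2207.03118.

\bibitem{PY4} V. Proietti and M. Yamashita, \emph{Homology and $K$-theory of dynamical systems IV. Further structural results on groupoid homology}, Ergodic Theory Dynam. Systems \textbf{45} (2025); arXiv:2310.09928.

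\bibitem{PY5} V. Proietti and M. Yamashita, \emph{Chern character for torsion-free ample groupoids}, arXiv:2509.07663.

\bibitem{Pu} I. F. Putnam, \emph{A homology theory for Smale spaces}, Mem. Amer. Math. Soc. \textbf{232} (2014), no. 1094.

\bibitem{PS} I. F. Putnam and J. Spielberg, \emph{The structure of $C^*$-algebras associated with hyperbolic dynamical systems}, J. Funct. Anal. \textbf{163} (1999), 279--299.

\bibitem{Ro} J. W. Robbin, \emph{A structural stability theorem}, Ann. of Math. \textbf{94} (1971), 447--493.

\bibitem{RS} J. W. Robbin and D. Salamon, \emph{Dynamical systems, shape theory and the Conley index}, Ergodic Theory Dynam. Systems \textbf{8}$^*$ (1988), 375--393.

\bibitem{Rob} C. Robinson, \emph{Dynamical Systems: Stability, Symbolic Dynamics, and Chaos}, 2nd ed., CRC Press, 1999.

\bibitem{Ru} D. Ruelle, \emph{Thermodynamic Formalism}, Addison-Wesley, 1978.

\bibitem{Sz} A. Szymczak, \emph{A cup product pairing and time-duality for discrete dynamical systems}, Topology \textbf{37} (1998), 1299--1311.

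\bibitem{Tu} J.-L. Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables}, $K$-Theory \textbf{17} (1999), 215--264.

\bibitem{W1} R. F. Williams, \emph{One-dimensional non-wandering sets}, Topology \textbf{6} (1967), 473--487.

\bibitem{W2} R. F. Williams, \emph{Expanding attractors}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{43} (1974), 169--203.

\end{thebibliography}

\end{document}
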